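\documentclass[11pt]{article}
\usepackage[a4paper,vmargin={3cm,3cm},hmargin={2.5cm,2.5cm}]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{definition}[prop]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\setlist[enumerate]{label=(\roman*)}

\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Mopt}{\mathbb{M}_{\mathrm{opt}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Optimal matchings on arbitrary unimodular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

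\begin{document}
\maketitle

\begin{abstract}
Take finite weighted graphs whose local limit is a unimodular random graph with i.i.d.\ atomless edge weights. We prove that their matchings of maximal weight converge locally, with no assumption on the geometry of the limit and none on the moments of the degrees or weights. This was known for Galton--Watson limits and, for particular weight laws, for tori, bounded-degree trees and graphs of degree at most three. The limiting matching is a deterministic function of the weighted graph, and it is the only optimal unimodular matching. We deduce a central limit theorem on arbitrary bounded-degree graphs when the support of the weight law is an interval. We also prove that the belief propagation equation has a unique solution for every atomless law.
\end{abstract}

\paragraph{Keywords:} Maximum weight matching, unimodular graphs, local limits, ground states, even factors.

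\paragraph{Mathematics Subject Classification:} 05C70, 60C05, 60F05, 60K35, 82B44.

\tableofcontents

\section{Introduction}

The size of a largest matching in a sparse graph is governed by local geometry. Karp and Sipser \cite{KS} computed it for Erd\H{o}s--R\'enyi graphs, and it is now known that the size per vertex converges along every locally convergent sequence \cite{EL,BLS}. When the edges carry random atomless weights, the matching of maximal weight is unique, and a finer question arises: does this matching itself have a local limit?

Following Aldous's work on the assignment problem \cite{Aldous}, Gamarnik, Nowicki and Swirszcz \cite{GNS} treated Erd\H{o}s--R\'enyi and random regular graphs with exponential weights. Enriquez, Liu, M\'enard and Perchet \cite{ELMP} gave a positive answer whenever the limit is a unimodular Bienaym\'e--Galton--Watson (UBGW) tree with degrees and weights of finite mean. They showed that such a tree has an optimal unimodular matching which is unique in law. Kang and Liu \cite{KL} then proved that this matching is a function of the weighted tree. They need no moment of the weights, but assume that the degrees have a second moment and that the support of the weight law is locally convex below its maximum. These proofs rest on a fixed point equation in law, which comes from the branching property.

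Beyond UBGW trees, the answer was known for special weights on special graphs. Lam and Sen \cite{LS} obtained it for exponential weights, on bounded-degree trees and on graphs of degree at most three. Krishnan and Ray \cite{KR} treated the tori approximating $\mathbb Z^d$, for a class of absolutely continuous laws containing the Gaussian.

We show that the answer is positive for every limit graph and every atomless law. Graphs are simple and locally finite, and $w(A)$ is the total weight of a finite edge set $A$. A matching $M$ of $(G,w)$ is a \emph{ground state} if $w(M\setminus N)\ge w(N\setminus M)$ for every matching $N$ such that $M\sd N$ is finite. A random matching $M$, which may use extra randomness, is \emph{unimodular} if $(G,o,w,M)$ is. Its performance, in the vertex-rooted form of \cite{ELMP}, is
\[
\perf(M)=\E\sum_{e\ni o}w(e)\ind_{e\in M}.
\]

\begin{theorem}[Existence and uniqueness on every unimodular graph]\label{th:unique}
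Let $(G,o)$ be a unimodular random graph with i.i.d.\ edge weights $w$ of atomless law $\omega$. There is a matching $\Mopt$, which is a measurable function of $(G,w)$ not depending on the root, with the following properties.
\begin{enumerate}
\item $\Mopt$ is almost surely a ground state, and every unimodular ground state equals $\Mopt$ almost surely.
\item If $\E\max_{e\ni o}w(e)_+<\infty$, then $\Mopt$ maximises $\perf$ among unimodular matchings, and every maximiser equals $\Mopt$ almost surely.
\end{enumerate}
\end{theorem}

The condition in (ii) serves only to make the performance finite. It holds when the degree and $\omega$ have finite means. The graph $G$ need not be a limit of finite graphs. When it is, $\Mopt$ attracts all nearly optimal matchings. Write $\OPT$ for the maximal weight of a matching.

\begin{theorem}[Local convergence of optimal and nearly optimal matchings]\label{th:conv}
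Let $G_n=(V_n,E_n,w_n)$ be finite random weighted graphs, and let $M_n$ be matchings of $G_n$ such that
\[
\frac{\OPT(G_n)-w_n(M_n)}{|V_n|}\longrightarrow0\quad\text{in probability.}
\]
Given these, let $o_n$ be a uniform vertex. If $(G_n,o_n,w_n)$ converges locally in law to $(G,o,w)$ as in Theorem~\ref{th:unique}, then $(G_n,o_n,w_n,M_n)$ converges locally in law to $(G,o,w,\Mopt)$.

If moreover the empirical distribution of the rooted weighted graphs converges in probability to the law of $(G,o,w)$, then the same holds with the matchings included.
\end{theorem}

Atoms in $[0,\infty)$ cannot be allowed. They create ties on a path with two edges, so that Theorem~\ref{th:unique} fails on this graph and Theorem~\ref{th:conv} fails on disjoint unions of its copies.

Since the limit is arbitrary, compactness turns Theorem~\ref{th:conv} into statements about all graphs of bounded degree. Let $B_r(e)$ be the set of vertices within distance $r$ of the edge $e$.

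\begin{coro}\label{co:local}
Fix an atomless law $\omega$, an integer $\Delta$ and $\eps>0$. There is $r$ such that the following holds in every finite graph $(V,E)$ of maximal degree at most $\Delta$ with i.i.d.\ weights of law $\omega$. Let $p_r(e)$ be the probability that the status of $e$ in the optimal matching changes when the weights of all edges not contained in $B_r(e)$ are resampled. Then $\sum_{e}p_r(e)\le\eps|E|$.
\end{coro}

\begin{coro}\label{co:clt}
Let $\omega$ be atomless, with support an interval and $0<\int t_+^2\,\omega(\mathrm dt)<\infty$. Let $G_n$ be any deterministic finite graphs of uniformly bounded degree with $|E_n|\to\infty$, carrying i.i.d.\ weights of law $\omega$. Then $\Var\OPT(G_n)$ is of order $|E_n|$, and
\[
\frac{\OPT(G_n)-\E\OPT(G_n)}{\sqrt{\Var\OPT(G_n)}}\longrightarrow\mathcal N(0,1)\quad\text{in law.}
\]
\end{coro}

The central limit theorem on bounded-degree graphs was left open in \cite{LS0}, and obtained in \cite{KR,LS} in the cases listed above. For random graphs with exponential weights, there are annealed versions \cite{Cao,JLS}, which Corollary~\ref{co:clt} does not contain.

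Our construction also controls boundary conditions that are chosen after seeing the weights. For a finite vertex set $S$, let $M_S$ be the optimal matching of the subgraph induced by $S$. Limits as $S\uparrow V$ are taken along the directed family of all finite vertex sets.

\begin{theorem}[Arbitrary boundary conditions]\label{th:boundary}
In the setting of Theorem~\ref{th:unique}, the following holds almost surely.
\begin{enumerate}
\item For every vertex $x$ and all large enough $S$, the vertex $x$ is matched in $M_S$ if and only if it is matched in $\Mopt$. Hence all ground states, unimodular or not, have the same unmatched vertices.
\item If $\supp\omega$ is an interval containing $0$, then $M_S\to\Mopt$ edge by edge as $S\uparrow V$. Hence $\Mopt$ is the only ground state.
\end{enumerate}
\end{theorem}

Part (ii) covers exponential, Gaussian and uniform weights on $[0,1]$. It establishes, on every unimodular graph, the correlation decay property assumed in \cite{LS}. We do not know whether its support assumption can be removed in general (see Section~\ref{sec:ext}). On UBGW trees it can.

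\begin{theorem}[The belief propagation equation for every atomless law]\label{th:rde}
Let $\omega$ be atomless and let $\hat\pi$ be any law on $\mathbb Z_+$. Exactly one law on $[0,\infty)$ solves
\begin{equation}\label{eq:rde}
Z\overset{\mathrm{(law)}}{=}\max\Big(0,\max_{1\le i\le N}(w_i-Z_i)\Big),
\end{equation}
where $N\sim\hat\pi$, $w_i\sim\omega$ and the copies $Z_i$ of $Z$ are independent. The iterates of \eqref{eq:rde} converge to this law from every initial law on $[0,\infty)$. On the associated UBGW tree, $M_S\to\Mopt$ almost surely.
\end{theorem}

Uniqueness was proved in \cite{ELMP} under a non-singularity assumption on $\omega$, and in \cite{KL} under the assumptions recalled above. The case of singular laws is raised as an open question in \cite{ELMP}.

\bigskip

The main argument is short. Two unimodular ground states can differ only along two-sided infinite paths. We show that the weights on such a path are \emph{rigid}: each is an explicit function of the others. On the other hand, an optimiser is \emph{flexible}: it takes only a bounded number of values as one weight runs over the real line. For atomless weights these two properties are incompatible. To obtain a flexible ground state on an arbitrary graph we optimise over \emph{even factors}, a two-copy version of matchings that has a monotone boundary condition even when the graph is not bipartite.

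Several ingredients have earlier sources. Mass transport along alternating paths is used in \cite{Aldous,ELMP,KR}. Following a ground state as one coupling varies is an idea from spin glasses \cite{NS}, applied to matchings in \cite{KR}. The opposition between rigidity and tolerance is familiar for point processes \cite{GP}. Even factors and their determinantal description go back to Cunningham and Geelen \cite{CG}, and Lemma~\ref{lem:mono} is a form of their discrete concavity \cite{KT}. Comparisons between extremal solutions of \eqref{eq:rde} or of its analogues appear in \cite{GNS,Wastlund,KL}.

\paragraph{Organisation of the paper}
Section~\ref{sec:prelim} sets up rigidity and flexibility. Section~\ref{sec:unique} constructs $\Mopt$ and proves Theorem~\ref{th:unique}, and Section~\ref{sec:finite} deduces Theorem~\ref{th:conv}. Section~\ref{sec:boundary} treats boundary conditions and the belief propagation equation. The corollaries are proved in Section~\ref{sec:appl}. Section~\ref{sec:ext} gives an extension and lists what remains open.

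\section{Unimodular matchings and alternating paths}\label{sec:prelim}

\subsection{Unimodularity}

A \emph{decoration} is a function on the vertices or edges, and sets are identified with their indicators. A random connected rooted decorated graph is \emph{unimodular} if
\[
\E\sum_xF(G,o,x)=\E\sum_xF(G,x,o)
\]
for every measurable $F\ge0$ on doubly rooted decorated graphs. We use the following standard facts from \cite{AL}. The component of a uniform root in a finite graph is unimodular. Unimodularity is preserved by local limits in law, by adding i.i.d.\ marks, and by adding decorations computed without reference to the root. A property that holds almost surely at the root holds almost surely at every vertex.

\begin{lemma}\label{lem:mtp}
Let a spanning subgraph $H$, a vertex set $\Sigma$ and a function $g$ on the vertices be decorations of a unimodular graph.
\begin{enumerate}
\item Almost surely, no infinite component of $H$ meets $\Sigma$ in a finite non-empty set. In particular, no component is a one-sided infinite path.
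\item If $g(o)$ is integrable, all components of $H$ are finite, and $g$ has a non-negative sum on each of them, then $\E g(o)\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), whenever a component meets $\Sigma$ in a finite non-empty set, let each of its vertices share a unit mass equally among that set. The expected mass sent by the root is at most $1$, so the mass it receives is almost surely finite. For the last assertion, take for $\Sigma$ the vertices of degree one in $H$. For (ii), let each vertex $x$ share $g(x)$ equally among its component, treating positive and negative parts separately.
\end{proof}

\subsection{Rigidity along alternating paths}

Weights $u$ are \emph{generic} if they are linearly independent over $\mathbb Q$. Almost surely, $w$ is generic. Consider a two-sided infinite path with consecutive edges $(e_i)_{i\in\mathbb Z}$, and write $u_i=u(e_i)$. We call the path \emph{balanced} if
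\begin{equation}\label{eq:balanced}
u_i-u_{i+1}+\dots+u_{i+2n}\ge0\qquad\text{for all }i\in\mathbb Z,\ n\ge0.
\end{equation}

\begin{lemma}\label{lem:paths}
Let $(G,o,u,M,N)$ be unimodular, where $u$ is generic and $M,N$ are ground states for $u$. Almost surely, $M\sd N$ is a disjoint union of balanced two-sided paths.
\end{lemma}

\begin{proof}
A finite component $K$ can be flipped in either matching. This forces $u(K\cap M)=u(K\cap N)$, contradicting genericity. One-sided paths are excluded by Lemma~\ref{lem:mtp}. On a two-sided path, a segment with an odd number of edges begins and ends in the same matching. Flipping the segment in that matching produces a matching, which gives \eqref{eq:balanced}.
\end{proof}

\begin{lemma}[Rigidity]\label{lem:rigid}
Let $(G,o,u,H)$ be unimodular, where the edge set $H$ is a disjoint union of balanced two-sided paths. Almost surely, for each of these paths and each indexing of its consecutive edges,
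\begin{equation}\label{eq:rigid}
u_0=\inf_{n\ge0}\big(u_{-1}-u_{-2}+\dots+u_{-2n-1}\big)+\sup_{n\ge1}\big(u_1-u_2+\dots-u_{2n}\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $e_i=x_ix_{i+1}$, and define $s_0=0$ and $s_{i+1}-s_i=(-1)^iu_i$. For $i$ even and $j$ odd, in either order, $s_j-s_i$ is the alternating sum \eqref{eq:balanced} over the segment between $x_i$ and $x_j$. It is non-negative, so $\sigma=\inf_{j\text{ odd}}s_j$ and $\sigma'=\sup_{i\text{ even}}s_i$ are finite.

For a vertex $x$ of the path, let $y(x)$ be the infimum of the alternating sums over the odd-length segments with endpoint $x$. Set $\delta(x)=y(x)-\inf y(x')$, where $x'$ ranges over the vertices at even distance from $x$ along the path. These quantities do not depend on the indexing. For odd $j$ we have $y(x_j)=s_j-\sigma'$, and so $\delta(x_j)=s_j-\sigma$.

Fix a rational $\eta>0$. Let $\Sigma$ consist of the vertices $x$ with $\delta(x)<\eta$ such that, in one of the two directions, no further vertex at even distance has $\delta<\eta$. Each path contains at most four such vertices, hence none by Lemma~\ref{lem:mtp}. The non-empty set $\{j\text{ odd}:s_j<\sigma+\eta\}$ is therefore unbounded in both directions. Letting $\eta\to0$ gives
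\[
\inf_{n\ge0}s_{-2n-1}=\sigma=\inf_{n\ge1}s_{2n+1}.
\]
The left side is the first term of \eqref{eq:rigid}, and the right side is $u_0$ minus the second term.
\end{proof}

\subsection{Flexible decorations}

To speak of a fixed edge, we choose a representative of $(G,o)$ with vertices in $\mathbb N$ that depends continuously on the isomorphism class \cite[Section~2]{AL}. The weights are read from an i.i.d.\ array indexed by all pairs of integers and independent of $G$. For a pair $e$, we write $w_{-e}$ for the array without the entry $w(e)$.

\begin{definition}
A decoration $X$ with values in a fixed finite set is \emph{$k$-flexible} if the following holds for every pair $e$. Possibly after enlarging the probability space, there are decorations $X^1,\dots,X^k$ such that $w(e)$ is independent of $(G,w_{-e},X^1,\dots,X^k)$, and $X\in\{X^1,\dots,X^k\}$ almost surely on the event that $e$ is an edge.
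\end{definition}

\begin{lemma}\label{lem:flex}
\begin{enumerate}
\item If $X$ is $k$-flexible and $h$ is measurable, then almost surely on the event that $e$ is an edge, $w(e)\ne h(G,w_{-e},X)$.
\item If each $X_n$ is $k$-flexible and $(G,w,X_n)$ converges in law to $(G,w,X)$, then $X$ is $k$-flexible.
\end{enumerate}
\end{lemma}

\begin{proof}
Each event $\{w(e)=h(G,w_{-e},X^l)\}$ is null, by independence and because $\omega$ is atomless. This gives (i). For (ii), fix $e$. The decorations range over a compact space, so along a subsequence $(G,w,X_n,X_n^1,\dots,X_n^k)$ converges in law. Independence and membership in the list both pass to the limit.
\end{proof}

\section{Optimal matchings on unimodular graphs: Theorem~\ref{th:unique}}\label{sec:unique}

\subsection{Even factors}

In this subsection the graph $(V,E)$ and the weights $u$ are deterministic. Let $R,C\subseteq V$ with $R$ finite. An \emph{$(R,C)$-factor} is a set of oriented edges, called arcs, such that:
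\begin{itemize}
\item all tails lie in $R$ and all heads lie in $C$;
\item each vertex is the tail of at most one arc and the head of at most one arc;
\item there is no directed cycle of odd length.
\end{itemize}
Thus a factor is a disjoint union of directed paths and even directed cycles. An edge used in both directions forms a $2$-cycle. The weight of a factor is the sum of the weights of its arcs, and $f(R,C)$ denotes the maximal weight. For $x\in R$ and $x\in C$ respectively, set
\[
\rho_x(R,C)=f(R,C)-f(R\setminus x,C),\qquad \kappa_x(R,C)=f(R,C)-f(R,C\setminus x).
\]
Both lie between $0$ and $\max_{e\ni x}u(e)_+$. The next lemma is proved in Section~\ref{sec:technical}.

\begin{lemma}\label{lem:mono}
The quantity $\rho_x(R,C)$ is non-increasing in $R$ and non-decreasing in $C$. The quantity $\kappa_x(R,C)$ is non-decreasing in $R$ and non-increasing in $C$.
\end{lemma}

Our boundary condition is $(R,C)=(\Lambda,V)$ with $\Lambda$ finite: arcs may leave $\Lambda$ but may not enter it. Let $F_\Lambda$ be an optimal $(\Lambda,V)$-factor, and let $m_\Lambda(e)\in\{0,1,2\}$ be the number of its arcs on the edge $e$. When $u$ is generic, $m_\Lambda$ does not depend on the choice of $F_\Lambda$.

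\begin{lemma}\label{lem:limit}
For each edge $e$ there is a set of at most two real numbers, depending measurably on the graph and on the other weights, such that $m_\Lambda(e)$ converges as $\Lambda\uparrow V$ whenever $u(e)$ lies outside this set.
\end{lemma}

\begin{proof}
Let $\Lambda$ contain both endpoints of $e$, and regard $t=u(e)$ as a variable. Deleting these two endpoints, put
\[
\psi_\Lambda(t)=f(\Lambda,V)-f(\Lambda\setminus e,V\setminus e).
\]
The subtracted term does not depend on $t$. Distinguishing the multiplicity of $e$ gives $\psi_\Lambda(t)=\max(a_\Lambda,b_\Lambda+t,2t)$ with $0\le a_\Lambda,b_\Lambda\le\psi_\Lambda(0)$. Moreover $m_\Lambda(e)$ is a subgradient of $\psi_\Lambda$ at $u(e)$.

Removing the two tails and the two heads one at a time writes $\psi_\Lambda(t)$ as a sum of two terms $\rho$ and two terms $\kappa$. Each is bounded and, by Lemma~\ref{lem:mono}, monotone in $\Lambda$. So $\psi_\Lambda$ converges pointwise. The limit has the form $\max(a,b+t,2t)$ and is differentiable outside at most two points. At a point of differentiability, subgradients of converging convex functions converge to the derivative.
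\end{proof}

\subsection{Construction of a ground state}

We return to the setting of Theorem~\ref{th:unique}. The proof of uniqueness will use perturbed weights, so we allow for them now.

\begin{prop}\label{prop:construct}
Let $\xi$ be a $k$-flexible edge decoration with values in $\{-1,1\}$ such that $(G,o,w,\xi)$ is unimodular. Let $\eps\ge0$ and $u=w+\eps\xi$. Almost surely, $m_\Lambda$ converges edge by edge to $2\cdot\ind_N$, where $N$ is a ground state for $u$. The pair $(\xi,N)$ is $3k$-flexible.
\end{prop}

\begin{proof}
\emph{Convergence.} A rational relation between the weights $u$ would express some $w(e)$ as a function of $(w_{-e},\xi)$. So $u$ is almost surely generic, by Lemma~\ref{lem:flex}(i). For the same reason, $u(e)$ avoids the exceptional values of Lemma~\ref{lem:limit}. Thus $m=\lim m_\Lambda$ exists. It is a function of $(G,u)$ that involves neither root nor labels, so $(G,o,w,\xi,m)$ is unimodular.

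\emph{Flexibility.} Fix $e$ and let $\xi^1,\dots,\xi^k$ be the corresponding list for $\xi$. Let $\Lambda_n$ be the ball of radius $n$ around the root. For $l\le k$ and $j\in\{0,1,2\}$, consider the best $(\Lambda_n,V)$-factor having exactly $j$ arcs on $e$, when the other edges have weights $w+\eps\xi^l$. This optimisation does not involve $w(e)$. Let $m^{l,j}$ be the edgewise lower limit of its multiplicities as $n\to\infty$. If $\xi=\xi^l$ and $m(e)=j$, then $F_{\Lambda_n}$ solves this constrained problem for all large $n$, so $m=m^{l,j}$. Hence $(\xi,m)$ is $3k$-flexible.

\emph{No edge has multiplicity one.} Let $H=\{e:m(e)=1\}$, which has degrees at most two. On any fixed finite set of edges, $m_\Lambda=m$ for large $\Lambda$. A finite component of $H$ is therefore a whole directed path or even cycle of $F_\Lambda$ for large $\Lambda$. Its edges split into two matchings, one of which may be empty, and their weights differ by genericity. Replacing the component by $2$-cycles on the heavier matching improves $F_\Lambda$, which is impossible. By Lemma~\ref{lem:mtp}, $H$ consists of two-sided paths.

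Take a segment $e_i,\dots,e_{i+2n}$ of such a path, and $\Lambda$ large. In $F_\Lambda$, remove the arcs on $e_i,e_{i+2},\dots,e_{i+2n}$ and complete the arcs on $e_{i+1},e_{i+3},\dots,e_{i+2n-1}$ to $2$-cycles. The result is again a $(\Lambda,V)$-factor, so optimality gives \eqref{eq:balanced}. By Lemma~\ref{lem:rigid}, on the event $e\in H$ the weight $w(e)=u(e)-\eps\xi(e)$ is a measurable function of $(G,w_{-e},\xi,m)$. By Lemma~\ref{lem:flex}(i) this event is null. Thus $m=2\cdot\ind_N$ for a matching $N$.

\emph{Ground state.} Let $N'$ be a matching with $N\sd N'$ finite. Choose $\Lambda$ containing the vertices of $N\sd N'$, and so large that $m_\Lambda=m$ on every edge touching them. In $F_\Lambda$ we may replace the $2$-cycles on $N\setminus N'$ by $2$-cycles on $N'\setminus N$. Hence $u(N\setminus N')\ge u(N'\setminus N)$.
\end{proof}

We \emph{define} $\Mopt$ to be the matching $N$ obtained for $\xi\equiv1$ and $\eps=0$. It is a $3$-flexible ground state and a function of $(G,w)$.

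\subsection{Optimality and uniqueness}

A competing ground state need not be flexible. We get around this by rewarding disagreement with $\Mopt$. From now on let
\[
\xi=1-2\cdot\ind_{\Mopt},
\]
and let $M_\eps$ be the ground state for $w+\eps\xi$ given by Proposition~\ref{prop:construct}. It is again a function of $(G,w)$. For an edge decoration $g$, write $\langle g\rangle=\E\sum_{e\ni o}g(e)$. For every matching $N$,
\begin{equation}\label{eq:xi}
\xi\,(\ind_N-\ind_{\Mopt})=\ind_{N\sd\Mopt}.
\end{equation}

\begin{prop}\label{prop:stable}
As $\eps\to0$, we have $\langle\ind_{M_\eps\sd\Mopt}\rangle\to0$.
\end{prop}

\begin{proof}
The pairs $(\Mopt,M_\eps)$ are $9$-flexible. Let $(G,o,w,\Mopt,M_0)$ be a limit in law of the labelled objects along a sequence $\eps\to0$. It is unimodular, and $(\Mopt,M_0)$ is $9$-flexible by Lemma~\ref{lem:flex}(ii). Changing $L$ edges of $M_\eps$ increases its $w$-weight by at most $L\eps$, so $M_0$ is a ground state for $w$.

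By Lemmas~\ref{lem:paths} and~\ref{lem:rigid}, on the event $e\in M_0\sd\Mopt$ the weight $w(e)$ is a measurable function of $(G,w_{-e},\Mopt,M_0)$. Lemma~\ref{lem:flex}(i) gives $M_0=\Mopt$ almost surely. The claim follows because the degree of the root in the symmetric difference is a bounded continuous function.
\end{proof}

The next lemma turns the ground state property into inequalities between expectations. Its proof is also in Section~\ref{sec:technical}.

\begin{lemma}\label{lem:compare}
Let $(G,o,u,u',N,N')$ be unimodular, where $N$ is a ground state for $u$ and $N'$ is a matching.
\begin{enumerate}
\item If $\langle|u|(\ind_N+\ind_{N'})\rangle<\infty$, then $\langle u\,(\ind_N-\ind_{N'})\rangle\ge0$.
\item If $N'$ is a ground state for $u'$ and $u-u'$ is bounded, then $\langle(u-u')(\ind_N-\ind_{N'})\rangle\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:unique}]
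(i) Let $M'$ be a unimodular ground state. Lemma~\ref{lem:compare}(ii) with $(u,N)=(w+\eps\xi,M_\eps)$ and $(u',N')=(w,M')$ gives
\begin{equation}\label{eq:key}
\langle\xi\,(\ind_{M_\eps}-\ind_{M'})\rangle\ge0 .
\end{equation}
By \eqref{eq:xi}, this reads $\langle\ind_{M'\sd\Mopt}\rangle\le\langle\ind_{M_\eps\sd\Mopt}\rangle$. Proposition~\ref{prop:stable} now shows that $M'=\Mopt$ almost surely.

(ii) The edges of $\Mopt$ have $w\ge0$, and those of $M_\eps$ have $w\ge-\eps$. So $\langle|w|\ind_N\rangle<\infty$ for these two matchings, and for every matching $N$ with $\perf(N)>-\infty$. Lemma~\ref{lem:compare}(i) shows that $\Mopt$ maximises $\perf$. If $M'$ is another maximiser, the same lemma with $u=w+\eps\xi$ gives
\[
\eps\,\langle\xi\,(\ind_{M_\eps}-\ind_{M'})\rangle\ge\perf(M')-\perf(M_\eps)\ge0.
\]
This is \eqref{eq:key} again, so $M'=\Mopt$ almost surely.
\end{proof}

\subsection{Proofs of the two technical lemmas}\label{sec:technical}

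\begin{proof}[Proof of Lemma~\ref{lem:mono}]
Only the neighbours of $R$ can be heads, so we may assume that the graph is finite. By continuity, we may assume that $u$ is generic. Reversing all arcs shows that $f(R,C)=f(C,R)$, so it suffices to treat $\rho_x$.

For $\beta>0$, let $A$ be an antisymmetric matrix with $A_{xy}=\pm e^{\beta u(xy)}$ on the edges and zeros elsewhere. Let $B=A[R,C]$ be the submatrix with rows $R$ and columns $C$. The Cauchy--Binet formula gives
\[
D(R,C):=\det(I+BB^{\mathsf T})=\sum_{\substack{R'\subseteq R,\ C'\subseteq C\\|R'|=|C'|}}\big(\det A[R',C']\big)^2 .
\]
A non-zero term in the expansion of $\det A[R',C']$ is a bijection $R'\to C'$ along edges, that is, a disjoint union of directed paths and cycles. Its modulus is the exponential of $\beta$ times its weight.

Reversing a cycle of length $\ell$ composes the bijection with the square of a permutation, so the term is multiplied by $(-1)^\ell$. Hence the terms containing an odd cycle cancel in pairs, and those that remain are factors. If two of them have the same weight, they have the same multiplicities by genericity. The orientation of their paths is fixed by $R'$ and $C'$, so they differ by reversing even cycles and have the same sign. There is thus no further cancellation, and
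\[
\lim_{\beta\to\infty}\frac1{2\beta}\log D(R,C)=f(R,C).
\]

Let $b$ be the row $x$ of $B$, and let $B_0$ consist of the other rows. The matrix determinant lemma and Cramer's rule give
\[
\frac{D(R,C)}{D(R\setminus x,C)}=1+b\,(I+B_0^{\mathsf T}B_0)^{-1}b^{\mathsf T}=\frac1{\big[(I+BB^{\mathsf T})^{-1}\big]_{xx}} .
\]
Enlarging $R$ adds a positive semidefinite matrix to $B_0^{\mathsf T}B_0$, so the middle expression does not increase. Enlarging $C$ adds a positive semidefinite matrix to $BB^{\mathsf T}$, so the last expression does not decrease. Take logarithms, divide by $2\beta$ and let $\beta\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
In case (i), take $u'=u$. Fix $p\in(0,1)$ and \emph{cut} each edge $e\in N'\setminus N$ independently with probability $p/(1+|u'(e)|)$. Let $H$ be the set of uncut edges of $N\sd N'$. Let $c(x)=|u'(e)|$ if a cut edge $e$ contains $x$, and $c(x)=0$ otherwise. Then $\E c(o)\le p$.

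An infinite component of $N\sd N'$ contains an edge of $N'$ with $|u'|\le n$ for some integer $n$. By Lemma~\ref{lem:mtp}(i) it contains infinitely many, so it is cut infinitely often. An infinite component of $H$ would thus be a one-sided path. Hence all components of $H$ are finite.

For each component $K$, the set $N\sd K$ is a matching, so
\begin{equation}\label{eq:cut1}
u(K\cap N)-u(K\cap N')\ge0 .
\end{equation}
Lemma~\ref{lem:mtp}(ii) gives $\langle u(\ind_N-\ind_{N'})\ind_H\rangle\ge0$, and (i) follows by letting $p\to0$.

For (ii), note that $N'\sd K$ becomes a matching once the cut edges touching $K$ are removed. Therefore
\[
u'(K\cap N')-u'(K\cap N)+\sum_{x\in K}c(x)\ge0 .
\]
Adding \eqref{eq:cut1} and applying Lemma~\ref{lem:mtp}(ii) yields $\frac12\langle(u-u')(\ind_N-\ind_{N'})\ind_H\rangle\ge-p$. Let $p\to0$.
\end{proof}

\section{Convergence of finite matchings: Theorem~\ref{th:conv}}\label{sec:finite}

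\begin{proof}[Proof of Theorem~\ref{th:conv}]
Adding a decoration with values in $\{0,1\}$ preserves tightness. Let $(G,o,w,M')$ be a subsequential limit of $(G_n,o_n,w_n,M_n)$. It is unimodular and $M'$ is a matching. By Theorem~\ref{th:unique}(i), it suffices to show that $M'$ is almost surely a ground state.

Call a vertex $x$ \emph{$(L,K,\eta)$-improvable} if the ball of radius $2L$ around $x$ has at most $K$ vertices, and the matching can be changed inside the ball of radius $L$ so as to gain more than $\eta$. This is an open condition in the local topology. If $M'$ fails to be a ground state with positive probability, then for some $L,K$ and $\eta>0$ the root is improvable with positive probability. The proportion $\alpha_n$ of improvable vertices in $(G_n,M_n)$ then satisfies $\liminf\E\alpha_n>0$ along the subsequence.

Greedily select at least $\alpha_n|V_n|/K$ improvable vertices at mutual distances greater than $2L$. Their improvements involve disjoint sets of vertices and can be made together, so
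\[
\OPT(G_n)-w_n(M_n)\ge\eta\,\alpha_n|V_n|/K .
\]
This contradicts the hypothesis on $M_n$ and proves the first assertion.

For the second, pass to a subsequence along which both hypotheses hold almost surely, and apply the first assertion to each resulting deterministic sequence.
\end{proof}

\begin{remark}
In \cite{ELMP} the root is a uniform oriented edge $(o_-,o_+)$. The convergence of optimal matchings holds in that setting too. Indeed, a subsequential limit, reweighted by $1/\deg(o_-)$ and rooted at $o_-$, is a unimodular ground state, and Theorem~\ref{th:unique}(i) identifies it.
\end{remark}

\section{Boundary conditions and belief propagation: Theorems~\ref{th:boundary} and~\ref{th:rde}}\label{sec:boundary}

\subsection{General graphs}

For a finite vertex set $S\ni x$, let $Z(S,x)=\OPT(S)-\OPT(S\setminus x)$, where vertex sets stand for induced subgraphs. For generic weights, $x$ is matched in $M_S$ if and only if $Z(S,x)>0$.

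\begin{lemma}\label{lem:sandwich}
In any weighted graph, for finite sets $S\supseteq\Lambda\ni x$,
\[
\kappa_x(\Lambda,V)\le Z(S,x)\le\rho_x(\Lambda,V\setminus x)\le\rho_x(\Lambda,V).
\]
\end{lemma}

\begin{proof}
An $(S,S)$-factor splits into two matchings of $S$. If $x$ is not a head, one of the two misses $x$. Conversely, the union of two matchings can be oriented into a factor, in which $x$ is not a head if one of them misses $x$. Hence
\[
f(S,S)=2\OPT(S),\qquad f(S,S\setminus x)=\OPT(S)+\OPT(S\setminus x).
\]
It follows that $Z(S,x)=\kappa_x(S,S)=\rho_x(S,S\setminus x)$. Now apply Lemma~\ref{lem:mono}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:boundary}]
If $N$ is a ground state and $S$ contains the $N$-partners of all its vertices, then $N$ restricted to $S$ equals $M_S$. Such sets $S$ exhaust $V$. So the statements about ground states follow from those about $M_S$, and a limit of $M_S$ can only be $\Mopt$.

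(i) Choose $\Lambda\ni x$ such that $m_\Lambda=2\cdot\ind_{\Mopt}$ on the edges containing $x$. If $x$ is unmatched in $\Mopt$, then $\rho_x(\Lambda,V)=0$. If it is matched, every optimal $(\Lambda,V)$-factor has a $2$-cycle at $x$, so $\kappa_x(\Lambda,V)>0$. Lemma~\ref{lem:sandwich} gives the claim for all $S\supseteq\Lambda$.

(ii) Fix an edge $e=vx$. In the graph $G\setminus v$, with vertex set $V'$, define
\[
t_1=\sup_\Lambda\kappa_x(\Lambda,V'),\qquad t_2=\inf_\Lambda\rho_x(\Lambda,V'\setminus x).
\]
These are monotone limits. They do not depend on the weights at $v$, and $0\le t_1\le t_2\le\sup\supp\omega$.

We claim that $t_1=t_2$ almost surely. Otherwise, condition on $G$ and on the weights away from $v$, and choose $\gamma>0$ with $t_2-t_1>2\gamma$. By the assumption on $\omega$, with positive probability $t=w(e)$ lies in $(t_1+\gamma,t_2-\gamma)$ while all other edges at $v$ have weight less than $\gamma/3$. Let $\Lambda\subseteq V'$ contain $x$, and consider the $(\Lambda\cup v,V)$-factors that use no edge at $v$ other than $e$. With no arc on $e$, with the single arc from $v$ to $x$, and with two arcs on $e$, the best weights are respectively
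\[
f(\Lambda,V'),\qquad t+f(\Lambda,V'\setminus x),\qquad 2t+f(\Lambda\setminus x,V'\setminus x).
\]
The middle one exceeds the other two by more than $\gamma$. A general factor has at most two other arcs at $v$, and they contribute less than $2\gamma/3$. Thus $m_{\Lambda\cup v}(e)=1$ for every $\Lambda$, contradicting Proposition~\ref{prop:construct}.

By Lemma~\ref{lem:sandwich} in $G\setminus v$, the limit
\begin{equation}\label{eq:z}
z(v,x)=\lim_{S\uparrow V}Z(S\setminus v,x)
\end{equation}
therefore exists almost surely. It does not depend on the weights at $v$, so the numbers $w(vx)-z(v,x)$, for $x\sim v$, are almost surely distinct and non-zero. In $M_S$, the vertex $v$ is matched to the neighbour maximising $w(vx)-Z(S\setminus v,x)$ if this maximum is positive, and is unmatched otherwise. This choice is the same for all large $S$.
\end{proof}

\subsection{Galton--Watson trees}

Recall that in the UBGW tree the root has offspring law $\pi$ and all other vertices have offspring law $\hat\pi$, where $\hat\pi_{k-1}\propto k\pi_k$. Every law $\hat\pi$ arises in this way, from $\pi_k\propto\hat\pi_{k-1}/k$ for $k\ge1$.

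\begin{proof}[Proof of Theorem~\ref{th:rde}]
The case $\hat\pi=\delta_0$ is trivial. Otherwise the generating functions $\phi$ and $\hat\phi$ of $\pi$ and $\hat\pi$ are strictly increasing on $[0,1]$. In a weighted Galton--Watson tree with offspring law $\hat\pi$, let $Z_n$ be the value of $Z(S,\text{root})$ when $S$ consists of generations $0$ to $n$. These values obey the recursion in \eqref{eq:rde}, started from $Z_0=0$. The recursion reverses order, so $Z_{2n}\uparrow Z^-$ and $Z_{2n+1}\downarrow Z^+$ with $Z^-\le Z^+$. Moreover, any non-negative values placed at depth at least $2n+1$ produce a value in $[Z_{2n},Z_{2n+1}]$ at the root. It therefore suffices to show that $Z^-$ and $Z^+$ have the same law. This gives the assertions on \eqref{eq:rde}. It also gives the existence of the limits \eqref{eq:z} at the root of the UBGW tree, hence everywhere, and then $M_S\to\Mopt$ as above.

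Let $h^\pm$ be the distribution functions of $Z^\pm$, and let $W\sim\omega$ be independent of $Z^\pm$. For $t\ge0$,
\[
h^\pm(t)=\hat\phi(q^\pm(t)),\qquad q^\pm(t):=\Prob(W-Z^\mp\le t)=1-\E\,h^\mp(W-t).
\]
The functions $q^\pm$ are continuous because $\omega$ is atomless. The root of the UBGW tree is unmatched in the ball of radius $n+1$ with probability $\phi(\Prob(W\le Z_n))$. By Theorem~\ref{th:boundary}(i) this converges as $n\to\infty$, so $q^+(0)=q^-(0)$.

Consequently $d=h^--h^+\ge0$ is continuous on $\mathbb R$ and vanishes on $(-\infty,0]$. If $t\ge0$ and $d(t)=0$, then $\E\,d(W-t)=q^-(t)-q^+(t)=0$, so $d(s-t)=0$ for all $s\in\supp\omega$. Applying this twice, for $s<s'$ in $\supp\omega$,
\[
d(t)=0\ \text{ and }\ 0\le t\le s\quad\Longrightarrow\quad d(t+s'-s)=0 .
\]
So $d$ vanishes at all multiples of $s'-s$ in $[0,s]$. The support has no isolated point, so $s$ and $s'$ can be taken arbitrarily close to any positive $s^*\in\supp\omega$. By continuity, $d=0$ on $[0,s^*]$. Finally, $q^\pm(t)=1$ for $t\ge\sup\supp\omega$. Hence $d\equiv0$.
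\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Locality on bounded-degree graphs}

\begin{proof}[Proof of Corollary~\ref{co:local}]
Suppose that there are graphs $G_n$ of maximal degree at most $\Delta$ with $\sum_ep_n(e)>\eps|E_n|$. Remove their isolated vertices, so that $|V_n|\le2|E_n|$. By compactness we may assume that they converge locally to a unimodular graph $(G,o)$, and then the weighted graphs converge too.

Since $\Mopt$ is a measurable function of $(G,w)$, there are $r$ and a continuous $[0,1]$-valued function $g(e)$ of the weighted ball $B_r(e)$ such that $\langle|\ind_{\Mopt}-g|\rangle<\eps/2$. Let $M_n$ be the optimal matching of $G_n$. By Theorem~\ref{th:conv}, for large $n$,
\[
\sum_{e\in E_n}\E|\ind_{e\in M_n}-g(e)|<\frac{\eps|V_n|}4\le\frac{\eps|E_n|}2 .
\]
For $n\ge r$ the resampling does not change $g(e)$, so $p_n(e)\le2\,\E|\ind_{e\in M_n}-g(e)|$. This is a contradiction.
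\end{proof}

\subsection{Gaussian fluctuations}

\begin{proof}[Proof of Corollary~\ref{co:clt}]
Drop the index $n$. Let $\Delta$ bound the degrees, let $M$ be the optimal matching and put $W=w(M)$. For each edge $e$,
\[
W=\OPT(G-e)+(w(e)-\theta_e)_+,
\]
where $G-e$ is $G$ without the edge $e$, and $\theta_e\ge0$ depends only on $w_{-e}$. Almost surely, $e\in M$ if and only if $w(e)>\theta_e$. Let $W-\E W=\sum_{A\ne\emptyset}W_A$ be the orthogonal Hoeffding decomposition, indexed by sets of edges. Then
\[
D_e:=\sum_{A\ni e}W_A=W-\E[W\mid w_{-e}]=\int\!\!\int_s^{w(e)}\ind_{t>\theta_e}\,\mathrm dt\,\omega(\mathrm ds).
\]
We have $|D_e|\le Y_e:=w(e)_++\int s_+\,\omega(\mathrm ds)$, so $\Var W\le\sum_e\E D_e^2=O(|E|)$.

\emph{Lower bound on the variance.} Let $c=\omega((0,\infty))/(8\Delta)$. Every edge of positive weight touches $M$, so $\E|M|\ge4c|E|$. Hence at least $2c|E|$ edges satisfy $\Prob(e\in M)\ge2c$. Choose $t_0$ with $\omega((t_0,\infty))=c$. For these edges $\Prob(\theta_e\le t_0)\ge c$, so $t\mapsto\E[W\mid w(e)=t]$ has slope at least $c$ on $(t_0,\infty)$. It follows that
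\begin{equation}\label{eq:varlower}
\sum_e\E W_{\{e\}}^2\ge c'|E|
\end{equation}
for some $c'>0$ depending only on $\omega$ and $\Delta$.

\emph{Localisation.} Let $\theta_e'$ and $D_e'$ be obtained by resampling the weights outside $B_r(e)$, and let $I_e$ be the interval between $\theta_e$ and $\theta_e'$. Then $\E\,\omega(I_e)=p_r(e)$. Also, $|D_e-D_e'|$ is at most the average over $s\sim\omega$ of the length of the part of $I_e$ between $s$ and $w(e)$. Since $\supp\omega$ is an interval, a subinterval of a fixed compact part of the support is short whenever its $\omega$-mass is small. Dominated convergence thus gives
\[
\E(D_e-D_e')^2\le\chi(p_r(e)),
\]
where $\chi$ is a bounded function depending only on $\omega$, with $\chi(p)\to0$ as $p\to0$.

Let $W^{(r)}$ be the sum of the $W_A$ such that all edges of $A$ lie in $B_r(e)$ for some $e\in A$. By orthogonality and Corollary~\ref{co:local},
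\begin{equation}\label{eq:approx}
\E\big(W-\E W-W^{(r)}\big)^2\le\sum_e\ \sum_{\substack{A\ni e\\A\not\subseteq B_r(e)}}\E W_A^2=\frac12\sum_e\E(D_e-D_e')^2\le\delta_r|E|,
\end{equation}
where $\delta_r\to0$ uniformly in the graph.

\emph{Conclusion.} Fix $r$. The sum $W^{(r)}$ has $O(|E|)$ centred terms, and their dependency graph has bounded degree. Its variance is of order $|E|$ by \eqref{eq:varlower}. Each $W_A$ is obtained from $\E[D_e\mid w|_A]$, for any $e\in A$, by centring in the other variables, so $|W_A|\le2^{|A|}Y_e$. The terms are therefore uniformly square-integrable, and truncating and recentring them at a large level changes $W^{(r)}/\sqrt{|E|}$ by a uniformly small amount in $L^2$.

A sum of uniformly bounded variables with a dependency graph of bounded degree is asymptotically normal when its variance is of the order of the number of terms \cite{BR}. Hence $W^{(r)}$ is asymptotically normal for each $r$. By \eqref{eq:varlower} and \eqref{eq:approx}, so is $W$.
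\end{proof}

\section{Extensions and open questions}\label{sec:ext}

\subsection{Rewards on unmatched vertices}

Let $(G,o)$ carry a unimodular real edge decoration $c$, and let $w$ be i.i.d., atomless and independent of $(G,c)$. The proofs of Theorems~\ref{th:unique}(i) and~\ref{th:conv} apply to the weights $w+c$, after replacing $G$ by $(G,c)$ throughout. Giving a reward $\nu(x)$ to each unmatched vertex $x$ amounts to taking $c(xy)=-\nu(x)-\nu(y)$. Local convergence therefore also holds for the monomer--dimer ground states of \cite{KR,KL}, on every unimodular limit and for any law of the rewards.

\subsection{What remains open}

Theorem~\ref{th:unique} identifies all unimodular ground states. We expect that there are almost surely no other ground states, for every atomless law. We have proved this only when the support is an interval containing $0$, or when the graph is a UBGW tree. In general, Theorem~\ref{th:boundary}(i) shows that two ground states can differ only along two-sided infinite paths.

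Lam and Sen \cite[Question~1.2]{LS} ask for decay of the influence of boundary conditions that is uniform over all edges of all bounded-degree graphs. Our arguments use unimodularity, so they concern a typical edge and give no rate. They do not settle that question.

\end{document}
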